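# The Furuta–Ohta and Seiberg–Witten invariants agree on all mapping tori of homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruberman and Saveliev computed the Furuta–Ohta invariant of the mapping torus of a finite order diffeomorphism of an integral homology 3-sphere. We remove the finite order hypothesis and carry out the same computation in Seiberg–Witten theory. This proves the Furuta–Ohta conjecture and the Mrowka–Ruberman–Saveliev conjecture for all mapping tori of integral homology spheres.

## 1. Introduction

Let $X$ be a closed oriented 4-manifold with the integral homology of $S^1\times S^3$, whose infinite cyclic cover has the integral homology of $S^3$. The Furuta–Ohta invariant $\lambda_{FO}(X)$ is one quarter of the signed count of irreducible flat $SU(2)$ connections on $X$. The invariant $\lambda_{SW}(X)$ is a count of monopoles corrected by an index.

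Furuta and Ohta [FO] conjectured that $\lambda_{FO}$ reduces modulo 2 to the Rohlin invariant. Mrowka, Ruberman and Saveliev [MRS] made the stronger conjecture that $\lambda_{FO}=-\lambda_{SW}$.

Such an $X$ fibers over the circle exactly when it is the mapping torus $X(Y,\tau)$ of an orientation preserving diffeomorphism $\tau$ of an oriented integral homology sphere $Y$. All pairs $(Y,\tau)$ below are of this kind. With the standard orientation and homology orientation, put
$$\Lambda_I(Y,\tau)=\lambda_{FO}(X(Y,\tau)),\qquad \Lambda_M(Y,\tau)=-\lambda_{SW}(X(Y,\tau)).$$
The letter $\Lambda$ stands for either invariant.

### Previous results

- Ruberman and Saveliev [RS1] identified $\Lambda_I$ with the equivariant Casson invariant for $\tau$ of finite order, and deduced the Rohlin congruence. Their explicit formulas cover the semi-free actions, namely free actions and cyclic branched covers of knots.
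- The equality $\Lambda_I=\Lambda_M$ was proved for free actions in [RS2]. Lin, Ruberman and Saveliev [LRS2, LRS3] extended it to all semi-free actions. They also treated cyclic branched covers that are only rational homology spheres.
- Ma [Ma1, Ma2, Ma3] proved surgery and fiber sum formulas in both theories, along tori that carry a generator of $H_1(X)$. These handle particular monodromies of infinite order, such as splices of covering translations.

### New results

**Theorem A.** *For every pair $(Y,\tau)$, we have $\Lambda_I(Y,\tau)=\Lambda_M(Y,\tau)$. In particular, $\lambda_{FO}(X(Y,\tau))$ is an integer congruent modulo 2 to the Rohlin invariant of $Y$.*

By (F2) below, this identifies the normalized characters of the whole mapping class group of $Y$ on instanton and monopole Floer homology. The next theorem extends the computation of [RS1] to arbitrary monodromy.

**Theorem B.** *For every pair $(Y,\tau)$ there are pairs $(Y_i,\tau_i)$, with $\tau_i$ of finite order, such that in both theories*
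$$\Lambda(Y,\tau)=\sum_i k_i\,\Lambda(Y_i,\tau_i).$$
*There is one term for each orbit of geometric pieces of the prime summands of $Y$. The number $k_i$ is the length of the orbit, and $Y_i$ is a Dehn filling of a piece in it.*

The pairs are constructed in Section 6, using two gluing formulas.

For the first, let $E\subset Y$ be a compact submanifold bounded by a torus. Suppose that $E,\tau E,\dots,\tau^{k-1}E$ are disjoint and $\tau^kE=E$. Let $m,\ell$ be a basis of $H_1(\partial E)$ such that $m$ bounds in $E$ and $\ell$ bounds in its complement. The return map $\tau^k$ preserves both slopes and the orientation, so it acts on $H_1(\partial E)$ by a sign $\varepsilon=\pm1$.

Replacing each $\tau^jE$ by a solid torus with meridian $\tau^jm$ gives a pair $(Y',\tau')$. Let $L\subset Y'$ be the core of the first solid torus, oriented by $\ell$, and choose $m$ to be its positive meridian. Put
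$$n=\sum_{j=1}^{k-1}\operatorname{lk}(L,\tau'^{\,j}L),\qquad v_0=\ell-nm .$$
Filling $E$ along $v_0$ and extending $\tau^k$ gives a pair $(Y'',\tau'')$.

**Theorem C (excision).** $\ \Lambda(Y,\tau)=\Lambda(Y',\tau')+k\,\Lambda(Y'',\tau'')$.

The case $k=\varepsilon=1$ is Ma's fiber sum formula. We need all $k$ and both signs.

For the second formula, let $T\subset Y$ be any embedded torus, not necessarily invariant or incompressible. For $c\in H_1(T)$, let $s_c$ be the Dehn twist along $T$ in the direction $c$. If $c$ is primitive, let $X^c$ be obtained from $X(Y,\tau)$ by the torus surgery that kills $c$ on a copy of $T$ in one fiber. It contains a parallel fiber $Y$.

**Theorem D (twisting).** *The function $c\mapsto\Lambda(Y,\tau s_c)-\Lambda(Y,\tau)$ is additive. For primitive $c$, its absolute value is bounded by a number depending only on the diffeomorphism type of $(X^c,Y)$.*

This is an analogue, for $b^+=0$, of the logarithmic transform formulas of [MM, MMS]. We use it to remove slide diffeomorphisms and pseudo-Anosov behaviour in Seifert pieces, which excision does not reach.

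We make no claim about non-fibered $X$, or about fibers that are only rational homology spheres.

## 2. Preliminaries

### 2.1. Quoted results

**(F1)** [MRS] Let $g$ be a metric on $X$ and $\beta$ an imaginary 1-form. Suppose that $D^++\beta$ is invertible after twisting by any flat $U(1)$ connection. Then
$$\lambda_{SW}(X)=\#\mathcal M(X,g,\beta)-w,\qquad w=\operatorname{ind}(D^++\beta)(W\cup\widetilde X_+)+\tfrac18\operatorname{sign}W .$$
Here $\widetilde X_+$ is half of the infinite cyclic cover, and $W$ is any compact spin filling of its boundary. Moreover, $\lambda_{SW}$ reduces modulo 2 to the Rohlin invariant.

**(F2)** [LRS1, An] In terms of the reduced Floer groups over $\mathbb Q$ and the Frøyshov invariants,
$$\Lambda_M=\operatorname{Lef}(\tau_*|HM^{\rm red}(Y))+h_M(Y),\qquad \Lambda_I=\tfrac12\operatorname{Lef}(\tau_*|\widehat I(Y))-h_I(Y).$$
In particular, both vanish when $Y=S^3$.

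**(F3)** [RS1, RS2] If $\tau$ generates a free action of a finite cyclic group, possibly trivial, then $\Lambda_I=\Lambda_M$.

**(F4)** [Ma1, Ma3] Suppose that $\tau$ preserves an oriented knot in $Y$. Let $(Y_q,\tau_q)$ be the result of $1/q$ surgery on that knot. Then $\Lambda(Y_q,\tau_q)$ is an affine function of $q\in\mathbb Z$.

We also use standard cylindrical end analysis, recalled in Sections 3.1 and 4.2.

### 2.2. The decompositions

Let $N$ be the flat mapping torus of $\pm\mathrm{id}$ on $T^2$. A *piece* is a compact connected 4-manifold with boundary $N$ (a left piece) or $-N$ (a right piece), with zero Euler characteristic and zero intersection form.

Write $J(P)=\operatorname{Hom}(H_1(P),U(1))$, with identity component $J_0(P)$ and restriction map $r:J(P)\to J(N)$. For a slope $v$, let $S_v$ be the standard filling of $N$ that kills $v$. It is $D^2\times T^2$ if $N=T^3$, and otherwise the mapping torus of the elliptic involution of a solid torus.

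**Twisting.** Here $N=T^3$. The left piece $M$ is the exterior of $T$ in $X(Y,\tau)$. Its first homology is $\mathbb Z^2$, generated by a section and the meridian $\mu$ of $T$, and $H_1(T)$ maps to zero. For a suitable sign of $\mu$,
$$X(Y,\tau s_c)=M\cup S_{\mu+c},\qquad X^c=M\cup S_c .$$

**Excision.** Isotope $\tau$ so that $\tau^k$ is linear on $\partial E$, and let $N$ be the mapping torus of this linear map. Let $F$ be the exterior of the orbit of $E$. The left pieces are the mapping torus $A$ of $\tau^k|_E$, and $A_0=S_m$. The right pieces are the mapping torus $B$ of $\tau|_F$, and the $S_v$ with $v\in\ell+\mathbb Zm$. Thus
$$A\cup B=X(Y,\tau),\qquad A_0\cup B=X(Y',\tau'),\qquad A\cup S_{v_0}=X(Y'',\tau''),$$
and $A_0\cup S_v$ is a mapping torus of $S^3$.

The group $H_1(F)$ is free on the classes $\tau^jm$. In it, $\ell=\sum_{j=1}^{k-1}n_j\tau^jm$, where $n_j=\operatorname{lk}(L,\tau'^{\,j}L)$. Since $n_{k-j}=\varepsilon n_j$, we have $n=0$ when $\varepsilon=-1$. The Wang sequence gives two facts:

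- $H_1(N)$ surjects onto both $H_1(A)$ and $H_1(A_0)$, with the same kernel $\langle m\rangle$.
- $H_1(N)\to H_1(B)$ has kernel $\langle v_0\rangle$ and cokernel of order $k$.

Consequently,
$$J(A)=J(A_0)\subset J(N),\qquad J(B)\to J(S_{v_0})\subset J(N)\ \text{ is a $k$-fold covering.}\tag{1}$$

Orient $J_0$ of the left pieces. For each union that is a mapping torus, orient $J_0$ of the right piece so that the fiber product over $J(N)$ has the standard homology orientation. The covering in (1) then preserves orientation on identity components.

When $N=T^3$, the class $r_*[J(S_v)]$ is, up to one overall sign, Poincaré dual to $v\in H_1(N)=H^1(J(N))$. Hence it is linear in $v$. We use the same rule to orient $J(S_c)$.

## 3. Theorems C and D for instantons

### 3.1. Analytic background

The flat $SU(2)$ connections on $T^3$ form $J(T^3)/\pm1$.

For the other $N$, they form a pillowcase with four arcs attached. Away from its corners, the pillowcase consists of irreducible binary dihedral connections. The arcs consist of abelian connections. Each arc has central endpoints, and its midpoint is a corner.

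Call the central connections and the corners *singular*. The Chern–Simons functional is Morse–Bott at all other flat connections, and it vanishes modulo periods on all flat connections.

On each piece we use small holonomy perturbations supported in the interior. We cut them off so that they vanish near the connections that are abelian on that piece. They give transversality near any prescribed compact set of irreducibles. They also compute $\lambda_{FO}$, since the equation is unperturbed near the reducibles. Solutions of charge zero have small energy, so there is no bubbling or breaking of trajectories.

We use the following facts about charge zero solutions on pieces with cylindrical ends. See [MMR, MM] and [Do2, Chapters 4–5], and [Do1] for orientations.

**(I1)** The moduli space is compact and has a continuous limit map to the flat connections on $N$. Generically, the irreducibles with limit in a nonsingular stratum form a manifold of dimension $(h^1-h^0)/2$, where $h^i$ are the adjoint Betti numbers of the limit. The other terms in the index formula vanish, because $\chi=\operatorname{sign}=0$ and an orientation reversing isometry of $N$ preserves each stratum. This dimension is $1$ for $T^3$ and for the pillowcase, and $0$ for the arcs.

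**(I2)** Near a solution with singular limit, the moduli space is cut out of a *thickened* moduli space. It is the preimage of the stable set under an equivariant map to a center manifold of the Chern–Simons flow. At irreducibles this map is generically transverse to the strata of the stable set.

At a flat connection $\theta$ on $P$, the thickened space is unobstructed if $H^2(P,N;\operatorname{ad}\theta)\to H^2(P;\operatorname{ad}\theta)$ vanishes. It is then modeled on $H^1(P;\operatorname{ad}\theta)$ modulo the stabilizer, and the derivative of the map is restriction to $N$.

**(I3)** As the neck is stretched, solutions converge to pairs with equal limits. A transverse pair of regular solutions with nonsingular limit glues to exactly one solution, provided one member is irreducible and the other has the same stabilizer as the limit.

**(I4)** A homology orientation identifies the determinant lines on a piece with the pullback of a local system on the limits. This local system depends only on $N$ and the side. Gluing gives the fiber product orientation, up to a universal sign. Along each component of abelian connections, the orientation is the product of an orientation of that component and the complex orientation of the normal operator. On the identity component, the first factor is the homology orientation.

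**Lemma 3.1.** *Generically, no irreducible solution in a given compact set has a singular limit.*

*Proof.* Since $N$ is flat, the parallel adjoint-valued 1-forms are a center manifold.

At a central connection on $T^3$, this is the space of $3\times3$ matrices, and the functional is a multiple of the determinant. On diagonal matrices the flow is $\dot x_1=-x_2x_3$ and its cyclic permutations, so it preserves each $x_i^2-x_j^2$. By singular value decomposition, the matrices converging to a nonzero limit have codimension 2. Those converging to zero are multiples of orthogonal matrices and have codimension 5. Solutions with central limit therefore have dimension at most $1+2-5<0$.

At a central connection on the other $N$, the representation space is a smooth 3-manifold. Solutions with central limit have dimension $-3$.

At a corner, the center manifold is $\mathbb R\oplus\mathbb C^2$, and the functional is a multiple of $x(|u_+|^2-|u_-|^2)$. Here $\mathbb C^2=H^1(T^2;\mathbb C)$, and $|u_+|^2-|u_-|^2$ is its Hermitian intersection form. After rescaling, the flow is
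$$\dot x=|u_-|^2-|u_+|^2,\qquad \dot u_\pm=\mp xu_\pm .$$
It preserves $u_+\bar u_-$ and $x^2-|u_+|^2-|u_-|^2$. Hence the stable set of the punctured pillowcase is the hypersurface
$$\mathcal H=\{x=|u_+|-|u_-|,\ u_+u_-\ne0\},\tag{2}$$
and all other convergent trajectories have $u_+u_-=0$. The stable set of the origin has codimension 3. Solutions with a corner limit have dimension at most $1+1-3<0$. ∎

The determinant line of the thickened problem extends over the whole center manifold, and $\mathcal H$ is invariantly cooriented. So the local system in (I4) has no monodromy around a corner. We fix a trivialization of it on the punctured pillowcase.

### 3.2. Proof of Theorem D for $\Lambda_I$

The trivial connection is isolated among flat connections on $Y$, and all the others are irreducible. Thus, for small perturbations, the solutions that are not close to trivial on the fiber $Y\subset M$ form a compact open set of irreducibles. This holds on $M$ and on every $M\cup S_v$.

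Let $\nu(v)$ be their signed count on $M\cup S_v$. By the usual cobordism argument, $|\nu(v)|$ is an invariant of the pair $(M\cup S_v,Y)$. A flat connection on a mapping torus that is trivial on the fiber is abelian. Therefore
$$\nu(\mu+c)=4\Lambda_I(Y,\tau s_c).$$

On $M$, these solutions form a closed 1-manifold with nonsingular limits. Its double cover $\widetilde C$ maps to $J(N)$. The local system in (I4) is trivial on each torus $J(S_v)$ away from the central points, so it is trivial, and $\widetilde C$ is oriented.

The solutions on $S_v$ are flat and abelian, and the noncentral ones are regular. Hence
$$\nu(v)=\tfrac12\,[\widetilde C]\cdot r_*[J(S_v)].$$
This is linear in $v$. It follows that $\Lambda_I(Y,\tau s_c)-\Lambda_I(Y,\tau)$ is additive in $c$, and equals $\nu(c)/4$ for primitive $c$. ∎

### 3.3. Proof of Theorem C for $\Lambda_I$

Put $S=S_{v_0}$ and $\nu(P,P')=4\lambda_{FO}(P\cup P')$, extended bilinearly. Since $\nu(A_0,S)=0$, we must show that
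$$\nu(A-A_0,\;B-kS)=0.\tag{3}$$

First, irreducible solutions cannot converge to a pair of abelian ones. If they did, they would eventually be unperturbed, hence flat. The irreducible flat connections on a mapping torus form a compact set. We would therefore obtain an irreducible representation that is abelian on both pieces. This is impossible, because $H_1(N)$ surjects onto the first homology of the left piece.

**The case $\varepsilon=1$.** A point $\theta\in J(P)$ with noncentral limit is regular, and is not a limit of irreducibles, if $H^*(P;\mathbb C_{\theta^2})=0$. The Wang sequence gives this vanishing for a generic character pulled back from the base circle. So the exceptional points form a proper analytic subset of the 2-torus $J(P)$.

Consider the irreducible solutions on $A$ with limit in $J(S)$. They form a compact set, because those near the abelian locus would be irreducible flat connections on $A\cup S$. Generically, they are finite in number and transverse, and their limits avoid the image of the exceptional set of $B$. The same holds for irreducibles on $B$ with limit in $J(A_0)$.

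It follows that neither member of a pair of irreducibles with equal limits can approach the abelian locus. Such pairs therefore form a compact set. Its expected dimension is $1+1-3$, so a further small perturbation makes it empty.

By (I3), each of the four counts in (3) now counts pairs with one irreducible and one abelian member. By (1) and (I4), an irreducible on the right has the same signed number of abelian partners on $A$ as on $A_0$. An irreducible on the left has $k$ times as many partners on $B$ as on $S$, with the same signs. This proves (3).

**The case $\varepsilon=-1$.** Put $k_B=k$, and $k_P=1$ for the other three pieces. Each $J(P)$ consists of two circles, each covering a circle of $J(N)$ exactly $k_P$ times. Let $C(P)$ be the oriented 1-manifold of irreducibles with limit in the punctured pillowcase. We determine its ends.

For $\theta\in J(P)$, write $\operatorname{ad}\theta=\mathbb R\oplus\mathbb C_z$, where $z$ is the holonomy around the base circle. If $z=1$, the cocycle space has dimension 3, so all nearby representations are abelian.

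Suppose $z\neq1$. The monodromy acts on the first cohomology of the fiber with simple eigenvalues, namely the roots of $z^{k_P}=-1$. Thus $H^1(P;\mathbb C_z)$ is $\mathbb C$ at these roots and zero otherwise. So irreducibles can accumulate only at the abelian connections over corners, and the abelian connections with nonsingular limit are regular.

Over a corner, $H^1(P;\mathbb C_z)$ injects into $H^1(T^2;\mathbb C)$. Its image is isotropic by Stokes' theorem on the fiber, since the $k_P$ boundary tori contribute equally. The exact sequence of $(P,N)$ shows that the obstruction in (I2) vanishes.

The map to the center manifold is therefore a $U(1)$-equivariant map with derivative
$$\mathbb R\oplus\mathbb C\ni(t,\zeta)\longmapsto(k_Pt,\;a_+\zeta,\;a_-\zeta),\qquad |a_+|=|a_-|\ne0 .$$
On the quotient half-plane, the equation in (2) has nonzero derivative in $t$. So exactly one regular arc of $C(P)$ ends at $\theta$, and there are no other irreducibles nearby. The set of possible $(a_+,a_-)$ is connected. By (I4), the sign of this end is therefore the local degree of $J(P)\to J(N)$, times a sign depending only on the corner and the side.

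Thus $C(P)$ has $k_P$ ends of one fixed sign at the corner belonging to $J_0(P)$. It has $k_P$ further ends, at the corner belonging to the other circle. These have the opposite sign, because the ends of a 1-manifold sum to zero. This also determines the orientation of the second circle. Hence (1) respects orientations on both circles.

As before, pairs with an abelian member now contribute zero to (3). Pairs of irreducibles with limit on an arc have expected dimension $0+0-1$ and do not occur. What remains is the intersection number
$$\big(C(A)-C(A_0)\big)\cdot\big(C(B)-kC(S)\big)$$
in the punctured pillowcase.

The ends of $C(A)$ and $C(A_0)$ both consist of the binary dihedral representations that kill $m$. They have the same images and signs, so the first factor is a compact cycle. In a punctured sphere, such a cycle is homologous to a combination of small loops around the punctures. The second factor is a locally finite cycle with algebraically zero ends at each puncture. The intersection number is therefore zero. ∎

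## 4. Theorems C and D for monopoles

As in [Ma2], we use the Floer complex of $N$ from [KM]. Coefficients are rational. Only finitely many pieces are considered at a time.

### 4.1. Metrics and Dirac operators

Each piece has a unique spin$^c$ structure extending the given torsion structure on $N$, because $H^2(P)\to H^2(N)$ is injective by Mayer–Vietoris. As reference connection, take a spin connection plus a compactly supported imaginary 1-form. Perturb the curvature equation by the curvature of this connection.

The reducibles on $P$ form a translate of $J_0(P)$, which we denote by the same symbol. It maps affinely, by $r$, to the torus $\mathbb T$ of flat spin$^c$ connections on $N$.

Let $K\subset\mathbb T$ be the common image for the left pieces. Along $K$, some curve in the fiber torus has the bounding spin structure, that is, holonomy $-1$. Harmonic spinors for flat connections on $N$ are parallel. So the Dirac operator of $N$ is invertible along $K$.

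Define a circle $Z\subset K$ as follows.

- For twisting, and for excision with $\varepsilon=-1$, let $Z=K$.
- For excision with $\varepsilon=1$, let $Z=K\cap r(J_0(B))$.

In excision we use only right pieces $S_v$ with $v\in\ell+2\mathbb Zm$. The spin structure on $N$ extends over these, so their images also meet $K$ in $Z$.

**Lemma 4.1.** *Fix compact families of connections on finitely many cylindrical end 4-manifolds, and of flat connections on the cross-sections of their ends. Assume that all their Dirac operators are invertible. Join any number of copies by necks of length at least $R$. On each neck or remaining end, let the connection be a path in the given family of speed at most $\delta$. For large $R$ and small $\delta$, the full Dirac operator satisfies $\|D\phi\|\ge\kappa\|\phi\|$, with a uniform $\kappa>0$.*

*Proof.* Choose cutoffs with $\sum\chi_j^2=1$ and $|d\chi_j|\le C/R_0$. Take each to be supported in a neck segment of length $R_0$, or in one manifold with collars of that length. On each support, $D$ differs by $O(\delta R_0)$ from a uniformly invertible operator. Also
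$$\sum_j\|D(\chi_j\phi)\|^2\le\|D\phi\|^2+C'R_0^{-2}\|\phi\|^2 .$$
Take $R_0$ large and then $\delta$ small. ∎

We arrange the following condition.

$(*)$ *On every piece, the Dirac operator is invertible at all reducibles over $Z$.*

On $S_v$, use a spin connection and a metric of nonnegative scalar curvature that is positive somewhere. Then all its Fredholm Dirac operators are invertible.

On $A$ and $B$ the index is zero, since gluing in some $S_v$ gives a closed manifold of index zero. Noninvertibility has real codimension two. Compactly supported 1-forms give transversality, by unique continuation. So a generic reference connection gives invertibility over any prescribed finite union of circles.

On $M$, choose a metric that is a product near a fiber $Y$, with invertible Dirac operator on $Y$, as in [LRS1]. Cutting along $Y$ leaves only a circle of reducibles, and the same argument makes these operators invertible. Stretching the neck along $Y$ and applying Lemma 4.1 gives invertibility over all of $J_0(M)$.

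There is one exception to these choices. On the piece $S_c$ of $X^c$, give the reference connection a small flux through the disk, so that its image in $\mathbb T$ misses $K$.

### 4.2. The gluing formula

Take a rectangular flat metric on $N$ for which $K$ and $Z$ are coordinate subtori. Let $f:\mathbb T\to\mathbb R$ be a sum of translated cosines, one in each coordinate. Its downward flow runs from left to right.

Choose the translations so that $K$ is attracting and, when $Z\ne K$, the circle $Z$ is invariant and repelling within $K$. Choose the remaining translations generically. Stable and unstable manifolds are open parts of coordinate subtori. The left pieces are transverse to the stable manifolds because they submerse onto $K$. The right pieces are transverse to the unstable manifolds because their images are generically placed planes, planes containing $Z$ and distinct from $K$, or all of $\mathbb T$.

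Perturb on necks and ends by $\delta f$, as in [KM, §35.1]. A reducible solution then consists of points of $J_0$ on the pieces, joined by a flow line of $f$. Indeed, its curvature minus the perturbing closed 2-form is closed and anti-self-dual, and has square zero. It therefore vanishes.

These connections are cut out transversally. The further small perturbations needed for regularity can thus be taken to vanish on the reducible locus.

Recall the chain level gluing theory of [KM, §§24–26]. The critical points are irreducible ($o$), boundary stable ($s$), or boundary unstable ($u$). Zero-dimensional moduli spaces on a left piece give chains $\psi_o,\psi_s$ counting irreducibles, and $\bar\psi=(\bar\psi_s,\bar\psi_u)$ counting reducibles. A right piece gives cochains $\psi^o,\psi^u,\bar\psi^s,\bar\psi^u$. Suppressing universal signs, we have:

- $\check\partial(\psi_o,\psi_s)=i(\bar\psi)$, where $i:\bar C\to\check C$ is the standard chain map.
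- $\hat\psi=(\psi^o,\ \bar\psi^s+\psi^u\bar\partial^s_u)$ represents a class in $\widehat{HM}(-N)$. Its image under $p_*:\widehat{HM}\to\overline{HM}$ is the class of the reducible count.
- If the neck stretching family has no reducible solutions in the blow-up, including broken ones, then
$$\#\mathcal M(P\cup P')=\langle(\psi_o,\psi_s),\hat\psi\rangle+\psi^u\bar\psi_u .\tag{4}$$

We check the last hypothesis. A possibly broken flow line from a left piece to a right piece stays in $K$ and ends in $Z$. It therefore lies in $Z$. By $(*)$ and Lemma 4.1, all the resulting Dirac operators are invertible, for long necks and small $\delta$. This excludes unbroken reducibles in the blow-up.

In a broken reducible, the spinors on the two pieces cannot be $L^2$. So the left limit is boundary unstable and the right limit is boundary stable. Some intermediate trajectory would then run from an unstable to a stable point. It would carry an $L^2$ harmonic spinor, contradicting Lemma 4.1.

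The same estimate holds as the neck perturbation is scaled to zero. Thus (4) computes the count in (F1). On $X^c$ there are no reducibles at all, and (4) computes a signed sum of ordinary Seiberg–Witten invariants.

**Lemma 4.2.** *For a right piece $P'$, the class $[\hat\psi(P')]$ is a linear function of $r_*[J_0(P')]\in H_*(\mathbb T)$.*

*Proof.* The map $p_*$ is injective. For $T^3$ this is [KM, Proposition 3.10.1], which also says that $\overline{HM}$ has rank three in each degree. For the other $N$, there are no irreducible critical points, and the Dirac operator is invertible on all of $\mathbb T$. Hence $\bar\partial^s_u=0$ and $p_*$ is injective, as in [KM, §36.1]. So it suffices to consider the reducible count.

For any piece $P$, consider a generator over a critical point of Morse index $j$, using $-f$ for right pieces. The reducible moduli space has dimension
$$b_1(P)-j+2d-2,$$
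where $d$ is the complex index of the Dirac operator with the weight determined by that generator. All our pieces have $c_1^2=\chi=\operatorname{sign}=0$, so their counts lie in the same degree.

If $j=b_1(P)$, then $d=1$ and each projectivized kernel is one positively oriented point. The coefficient is the intersection number of $J_0(P)$ with the stable manifold. This is linear in $r_*[J_0(P)]$.

The only other possibility is $N=T^3$ and $j=d=0$. Since $f$ is perfect, the only possible component of $\bar\partial$ runs from the maximum to the minimum. The complex has rank four in each degree and its homology has rank three. So the generator over the minimum is a boundary. ∎

**Lemma 4.3.** *At the chain level, $\bar\psi(M)=0$ and $\bar\psi(A)=\bar\psi(A_0)$.*

*Proof.* The coefficients with $j=b_1(P)$ vanish for $M$, whose image is a circle. They agree for $A$ and $A_0$ by (1).

It remains to consider the minimum when $N=T^3$. For $a\in J_0(P)$, let $D^f_a$ be the Dirac operator coupled to $a$ on $P$ and to the flow line from $r(a)$ on the end. The coefficient is the signed number of points $a$ flowing to the minimum at which $D_a^f$ has $L^2$ kernel. For $M$ and $A_0$ there are none, by Lemma 4.1.

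For $A$, the points of $J_0(A)=K$ that do not flow to the minimum form two circles. We may assume that the operators $D_a$, defined without the flow, are invertible on these circles. By Lemma 4.1, the operators $D_a^f$ are invertible on a neighborhood $U$ of the circles. They remain so if the flow is stopped at any time in $[0,\infty]$.

On $K\setminus U$, varying the stopping time gives a norm continuous Fredholm homotopy from $D_a^f$ to $D_a$. The coefficient is therefore $\pm c_1(\operatorname{ind}D_a)[K]$.

To compute this number, deform the reference connection to the spin connection. Charge conjugation takes the index bundle to its conjugate. It covers $a\mapsto-a$, which preserves the orientation of the 2-torus $K$. Hence the number is zero. ∎

By Lemma 4.3, the chains $(\psi_o,\psi_s)$ of $M$ and of $A-A_0$ are cycles, and the last term of (4) drops out for them. Lemma 4.2 now gives the following.

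**Proposition 4.4.** *Each of $\#\mathcal M(M\cup P')$ and $\#\mathcal M(A\cup P')-\#\mathcal M(A_0\cup P')$ is a linear function of $r_*[J_0(P')]$.*

### 4.3. Proof of Theorem D for $\Lambda_M$

The periodic end associated with $M\cup S_{\mu+c}$ consists of blocks with invertible Dirac operators, joined by long necks. By Lemma 4.1 and additivity of the index,
$$w=\operatorname{ind}D^+\big(W\cup[0,\infty)\times Y\big)+\tfrac18\operatorname{sign}W .$$
This is independent of $c$. By Proposition 4.4, the function in Theorem D is additive. For primitive $c$, it equals $\pm\#\mathcal M(X^c)$.

The manifold $X^c$ has $b_1=2$ and $b^+=1$. Its cup product on $H^1$ vanishes, because one basis element is dual to the homology sphere $Y$. The wall crossing formula [LL] shows that its Seiberg–Witten invariants with $c_1(\mathfrak s)^2=0$ are independent of the chamber. The finite sum
$$\sum_{c_1(\mathfrak s)^2=0}|SW(X^c,\mathfrak s)|$$
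is the required bound. ∎

### 4.4. Proof of Theorem C for $\Lambda_M$

We first show that, for $v\in\ell+2\mathbb Zm$ and long necks,
$$w(A\cup B)-w(A_0\cup B)=k\big(w(A\cup S_v)-w(A_0\cup S_v)\big).\tag{5}$$
The argument is index excision with periodic ends; compare [Ma1].

Let $H$ be the solid torus with meridian $m$. Choose compact spin manifolds $V$ and $V_0$ with boundaries $-H\cup E$ and $-H\cup H$. For $P'=B$ or $S_v$, choose a spin filling $W_{P'}$ of the fiber of $A_0\cup P'$.

Attach copies of $V$ or $V_0$ to $W_{P'}$ along the copies of $H$. This gives fillings for all four fibers in (5). Signatures add under these gluings by Wall's formula [Wall], since $H$ and $E$ determine the same Lagrangian in $H_1(\partial E)$. So the signature terms in (5) cancel.

Now attach the periodic ends. The infinite cyclic cover of $A\cup B$ contains $k$ copies of the infinite cyclic cover of $A$. After moving the cut by a compact isotopy, we may identify the attached halves of these copies. All necks then have the same cross-section $H\cup\widetilde N_+$.

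Take the disjoint union of the manifold for $A\cup B$ and $k$ copies of the one for $A_0\cup S_v$. Switching $k$ pairs of necks gives the manifold for $A_0\cup B$ and $k$ copies of the one for $A\cup S_v$.

Identify spinors on the two unions using, along each pair of necks, a path in $U(2)$ from the identity to the transposition. For necks of length $R$, the Dirac operators then differ by $O(1/R)$ in norm. Outside a compact set they have a lower bound independent of $R$, by Lemma 4.1 and the Fourier–Laplace transform. Their indices therefore agree for large $R$. This proves (5).

If $n$ is even, put $v_\pm=v_0$. If $n$ is odd, put $v_\pm=v_0\pm m$; in this case $\varepsilon=1$. In both cases $v_\pm\in\ell+2\mathbb Zm$, and (1) gives
$$r_*[J_0(B)]=\tfrac k2\sum_\pm r_*[J_0(S_{v_\pm})].$$
Combining Proposition 4.4, equation (5) and $\lambda_{SW}(A_0\cup S_v)=0$, we obtain
$$\lambda_{SW}(A\cup B)-\lambda_{SW}(A_0\cup B)=\tfrac k2\sum_\pm\lambda_{SW}(A\cup S_{v_\pm}).$$
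The right side is $k\lambda_{SW}(A\cup S_{v_0})$. This is immediate for even $n$, and follows from (F4) for odd $n$. ∎

## 5. Slides and Seifert manifolds

Fix $Y$ and one of the two invariants, and let $\Gamma=\pi_0\operatorname{Diff}^+(Y)$. By (F2),
$$\Lambda=\sum_\rho c_\rho\operatorname{tr}\rho$$
for finitely many distinct irreducible complex representations $\rho$ of $\Gamma$, with $c_\rho\neq0$. In this section, $\rho$ denotes any of them.

Extend $\Lambda$ linearly to $\mathbb C\Gamma$. This algebra surjects onto the product of the endomorphism algebras of the $\rho$. Hence
$$\Lambda(ga)=0\ \text{ for all }g\in\Gamma\quad\Longrightarrow\quad\rho(a)=0 .\tag{6}$$
Theorem D therefore gives
$$(\rho(s)-1)^2=0\quad\text{for every Dehn twist $s$ along a torus.}\tag{7}$$

If $Y=Y_1\#Y_2$, we can drag the summand $Y_2$ around a framed loop in $Y_1$. This defines a homomorphism from the fundamental group $\pi_1(Y_1)\times\mathbb Z/2$ of the frame bundle of $Y_1$ to $\Gamma$. We call its values *slides*. They include the twist along the connected sum sphere.

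**Proposition 5.1.** *Every slide lies in $\ker\rho$.*

*Proof.* Represent the framed loop by a framed knot. The slide is a Dehn twist along the boundary of its tubular neighborhood. By (7), the whole group $\pi_1(Y_1)\times\mathbb Z/2$ acts by unipotent matrices. By Kolchin's theorem, its image is nilpotent and torsion free. The image is also finitely generated with finite abelianization, so it is trivial. ∎

Now let $Y=\Sigma(a_1,\dots,a_p)$ be a Seifert homology sphere with $p\ge3$ singular fibers. Let $\iota$ be the complex conjugation involution. Let $G_p$ be the pure mapping class group of the sphere with $p$ marked points. Lifting twists along curves to twists along vertical tori gives a homomorphism $G_p\to\Gamma$.

Every diffeomorphism of $Y$ is isotopic to a fiber preserving one [Wa, BO]. It preserves each singular fiber, since the $a_i$ are distinct. An orientation preserving diffeomorphism covering the identity of the base is isotopic to the identity, since $H^1(S^2)=0$. Thus the image of $G_p$ has index at most two, and generates $\Gamma$ together with $\iota$.

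**Proposition 5.2.** *The image of $G_p$ lies in $\ker\rho$. Hence $\Lambda(Y,\tau)$ equals $\Lambda(Y,\mathrm{id})$ or $\Lambda(Y,\iota)$, according as $\tau$ preserves or reverses the orientation of the fibers.*

*Proof.* Let $\Sigma$ be the base with disks around the marked points removed. Suppose that curves $a,b$ and a boundary parallel curve $d$ bound a pair of pants in $\Sigma$. We claim that
$$(\rho(s_b)-1)(\rho(s_a)-1)=0.\tag{8}$$

Fix $g\in\Gamma$, and apply Theorem D to the monodromy $gs_b^j$ and the twist $s_a$. The manifold $X^a$ is obtained from $X(Y,g)$ by two surgeries inside $(\Sigma\times I)\times S^1$. They are the products with $S^1$ of $0$-surgery on $a$ and $\pm1/j$ surgery on $b$, relative to the surface framings.

After the first surgery, the pair of pants caps off to an annulus. This makes $b$ isotopic to $d$ as a framed knot. The twist $s_d$ is isotopic to the identity within a neighborhood of a singular fiber. So the pair $(X^a,Y)$ is independent of $j$ up to diffeomorphism.

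By Theorem D, $\Lambda(gs_b^j(s_a-1))$ is bounded in $j$. By (7) it is affine in $j$, so it is constant. Now (6) gives (8).

The restriction of $\rho$ to $G_p$ is semisimple, by Clifford's theorem. We show by induction on $p$ that any semisimple representation of $G_p$ satisfying (7) and (8) is trivial. The group $G_3$ is trivial.

For $p\ge4$, the kernel of $G_p\to G_{p-1}$ is the point pushing subgroup. Pushing around a simple loop gives an element $h=s_as_b^{-1}$, with $a,b$ as in (8). Relations (7) and (8) imply
$$\rho(h)+\rho(h)^{-1}=2.$$
Choose the standard generators $h_i$, so that each $h_i$ and each $h_ih_j$ with $i<j$ is a simple loop. Put $x_i=\rho(h_i)-1$. Then
$$x_i^2=0,\qquad x_ix_j+x_jx_i=0 .$$
Thus the $x_i$ generate a nilpotent algebra. The point pushing subgroup therefore has a nonzero fixed vector in each irreducible summand. Being normal, it acts trivially. The representation factors through $G_{p-1}$, where (7) and (8) still hold. This completes the induction. ∎

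## 6. Proofs of the main theorems

### Proof of Theorem B

**Step 1: reduction to prime manifolds.** Suppose $Y$ is not prime. Write it as a holed 3-sphere with its punctured prime summands attached. The group $\Gamma$ is generated by slides and by diffeomorphisms preserving the holed sphere [HW, §2]. By Proposition 5.1, we may assume that $\tau$ preserves the holed sphere.

Let $Y_1$ be a summand whose orbit has length $k$. After an isotopy, $\tau^k$ is the identity near the boundary sphere of the punctured $Y_1$. Drill an unknotted tunnel in this collar, and call the rest of the summand $E$.

Apply Theorem C to $E$. Here $Y''=Y_1$, and $Y'$ is the connected sum of the summands outside this orbit. Induction reduces the theorem to prime $Y$.

**Step 2: cutting along tori.** A prime homology sphere is irreducible. Isotope $\tau$ to preserve the JSJ tori. They all separate, so their dual graph is a finite tree.

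If $\tau$ inverts an edge, replace that torus by two parallel copies. Then $\tau$ fixes a vertex, which we take as the root. Apply Theorem C to the orbit of a leaf other than the root, and repeat until only the root remains. This gives
$$\Lambda(Y,\tau)=\sum_i k_i\,\Lambda(Y_i,\tau_i),$$
with one term for each orbit of vertices. Here $Y_i$ is a homology sphere obtained by Dehn filling the corresponding piece, and $\tau_i$ extends the return map $\tau^{k_i}$. An inserted $T^2\times I$ fills to $S^3$ and contributes zero.

**Step 3: the geometric pieces.** By geometrization, each piece is hyperbolic or Seifert fibered.

On a hyperbolic piece, the return map is isotopic to an isometry, by Mostow–Prasad rigidity and [Wa, GMT]. This isometry has finite order and preserves the filling slopes, so it extends periodically over the solid tori. Extensions over solid tori are unique up to isotopy. Hence $\tau_i$ is isotopic to a map of finite order.

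A filling of a Seifert piece is either Seifert fibered or a connected sum of lens spaces and copies of $S^1\times S^2$. So $Y_i$ is $S^3$ or some $\Sigma(a_1,\dots,a_p)$. By (F2) or Proposition 5.2, we may replace $\tau_i$ by $\mathrm{id}$ or $\iota$.

All these choices are the same in the two theories. ∎

### Proof of Theorem A

By Theorem B, we may assume that $\tau$ has finite order $d$. The action need not be semi-free. Its points with nontrivial stabilizer form a link, and we induct on the number of components. If there are none, apply (F3).

Otherwise, let $L$ be a component. It is fixed by a subgroup of prime order, whose fixed set is a single circle by Smith theory. Thus $\tau(L)=L$. Moreover, $\tau$ preserves the orientation of $L$. If it did not, it would fix a point of $L$, and near that point $L$ would be the rotation axis of $\tau$, a contradiction.

On the boundary of an invariant tubular neighborhood, $\tau$ is translation by $(am+b\ell)/d$. Here $m,\ell$ are the meridian and Seifert longitude of $L$, and $\gcd(a,b,d)=1$.

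The action extends over $1/q$ surgery on $L$, and it rotates the new core by $(b-qa)/d$. By the Chinese remainder theorem, $\gcd(b-qa,d)=1$ for infinitely many $q$. For these $q$, the action on the new solid torus is free. The induction hypothesis then gives
$$\Lambda_I(Y_q,\tau_q)=\Lambda_M(Y_q,\tau_q).$$
By (F4), both sides are affine in $q$. They therefore agree for all $q$, including $q=0$. The statement about the Rohlin invariant follows from (F1). ∎
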